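\documentclass[a4paper, leqno, 12pt]{article}

\title{\textsc{Optimal Arakelov and Szpiro inequalities in positive characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gdiv}{div}
\DeclareMathOperator{\sw}{sw}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
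\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\pd}{\partial}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\footnotesize\textsc{Abstract.-} Let $f:X\rightarrow B$ be a semistable fibration of genus $g\geq 2$ in characteristic $p>0$, with $s$ singular fibers and base of genus $b$. If the Kodaira-Spencer class of $f$ is not zero, a theorem of Szpiro bounds $\omega_{X/B}^{2}$ by $4g(g-1)(2b-2+s)$. We show that the constant can be lowered to $2g(g-1)$, and no further, for every $g$ and every odd $p$. We also find the best constants for the degree of $f_{\ast}\omega_{X/B}$ and for the number of nodes, namely $g^{2}/2$ and $2g(2g+1)$. Thus the complex inequalities of Vojta, Arakelov and Beauville fail in odd characteristic by a factor of exactly $g$.\\

\textsc{R\'esum\'e.-} Soit $f:X\rightarrow B$ une fibration semi-stable de genre $g\geq 2$ en caract\'eristique $p>0$, ayant $s$ fibres singuli\`eres et une base de genre $b$. Si sa classe de Kodaira-Spencer est non nulle, un th\'eor\`eme de Szpiro majore $\omega_{X/B}^{2}$ par $4g(g-1)(2b-2+s)$. Nous montrons que la meilleure constante est $2g(g-1)$, pour tout $g$ et tout $p$ impair. Pour le degr\'e de $f_{\ast}\omega_{X/B}$ et le nombre de points doubles, les meilleures constantes sont $g^{2}/2$ et $2g(2g+1)$.

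\normalsize

\tableofcontents

\section{Introduction}
Let $k$ be an algebraically closed field, $B$ a smooth projective connected curve of genus $b$ over $k$, and $f:X\rightarrow B$ a semistable fibration of genus $g\geq 2$ with $s$ singular fibers. Write $\omega_{f}$ for the relative dualizing sheaf. The variation of $f$ is measured by three integers: the self-intersection $\omega_{f}^{2}$, the degree $\lambda_{f}=\deg f_{\ast}\omega_{f}$, and the total number $\delta_{f}$ of nodes in the fibers. This paper is about the bounds for these integers in terms of
\begin{displaymath}
	\mu_{f}=2b-2+s.
\end{displaymath}
Over the complex numbers, a non-isotrivial fibration satisfies
\begin{equation}\label{equation:complex}
	\omega_{f}^{2}\leq (2g-2)\mu_{f},\qquad \lambda_{f}\leq\frac{g}{2}\,\mu_{f},\qquad \delta_{f}\leq(4g+2)\mu_{f}.
\end{equation}
These are Vojta's canonical class inequality \cite{Vojta}, Arakelov's inequality \cite{Arakelov} in the form given by Deligne \cite{Deligne}, and Beauville's extension to higher genus of Szpiro's discriminant inequality \cite{Beauville}.

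In characteristic $p>0$, a base change by Frobenius multiplies the three left hand sides by $p$ and does not change $\mu_{f}$. One therefore assumes that the Kodaira-Spencer class of $f$ is not zero. Under this assumption Szpiro \cite{Szpiro} proved
\begin{equation}\label{equation:Szpiro}
	\omega_{f}^{2}\leq 4g(g-1)\mu_{f},
\end{equation}
which is the boundedness statement behind his proof of the conjectures of Shafarevich and Mordell over function fields of positive characteristic. The constant in (\ref{equation:Szpiro}) is quadratic in $g$, whereas those in (\ref{equation:complex}) are linear. To our knowledge, it has remained open what the best constant is, and even whether it is linear or quadratic in $g$. We determine it, together with the best constants for $\lambda_{f}$ and $\delta_{f}$, in every genus and every odd characteristic. The upper bounds are the following.

\begin{theoremA}
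Let $k$ be an algebraically closed field of characteristic $p>0$, and $f:X\rightarrow B$ a semistable fibration of genus $g\geq 2$ over $k$ whose Kodaira-Spencer class is not zero. Then
\begin{displaymath}
	\omega_{f}^{2}\leq 2g(g-1)\mu_{f},\qquad \lambda_{f}\leq\frac{g^{2}}{2}\,\mu_{f},\qquad \delta_{f}\leq 2g(2g+1)\mu_{f}.
\end{displaymath}
\end{theoremA}

The theorem is a special case of a bound that improves with the number of poles needed to lift a vector field from $B$ to $X$ (Theorem \ref{theorem:depth}). In particular, if the Kodaira-Spencer map on the Hodge bundle has rank at least $r$, with $1\leq r\leq(g-1)/2$, then the three constants can be multiplied by $2/(r+1)$ (Corollary \ref{corollary:rank}). We apply Bogomolov's instability theorem to the logarithmic cotangent bundle of $X$, and estimate the destabilizing divisor by two uses of the Hodge index theorem.

Each constant in Theorem A is $g$ times the corresponding constant in (\ref{equation:complex}). Our second result says that this loss is unavoidable.

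\begin{theoremB}
Let $k$ be an algebraically closed field of odd characteristic $p$, and let $g\geq 2$. For every power $q$ of $p$ there is a semistable fibration $f_{q}$ of genus $g$ over $k$, with hyperelliptic generic fiber and non-zero Kodaira-Spencer class, such that
\begin{displaymath}
	\frac{\omega_{f_{q}}^{2}}{\mu_{f_{q}}}\to 2g(g-1),\qquad \frac{\lambda_{f_{q}}}{\mu_{f_{q}}}\to\frac{g^{2}}{2},\qquad \frac{\delta_{f_{q}}}{\mu_{f_{q}}}\to 2g(2g+1)
\end{displaymath}
as $q\to\infty$.
\end{theoremB}

The generic fiber of $f_{q}$ is the curve
\begin{displaymath}
	y^{2}=\prod_{i=1}^{2g+1}(w-w_{i}),\qquad w_{i}^{q}+w_{i}^{q-1}=t\,\ell_{i}(t)^{q^{2}},
\end{displaymath}
where the $\ell_{i}$ are general polynomials of degree one. The factor $t$ forces all the $w_{i}$ to satisfy the same Riccati equation, so that the Kodaira-Spencer class is a non-zero class concentrated at the point at infinity. The exponent $q^{2}$ makes the singular fibers few and their nodes thick. The genus of the base then comes almost entirely from wild ramification over $t=\infty$. Since we take just one root of each equation, $q$ can grow while $g$ stays fixed. The fibrations can moreover be chosen generically ordinary (Remark \ref{remark:ordinary}).

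In characteristic $2$ our answer is not complete. There Theorem A is not optimal: for $g\geq 5$ the constant $2g(g-1)$ can be replaced by $\frac{4}{3}g(g-1)$. For $g\not\equiv 2\bmod 3$ we show that it cannot be taken smaller than $\frac{1}{6}g(7g-9)$ (Corollary \ref{corollary:two}). So the growth is again quadratic, but we do not determine the exact value.

The earlier work closest to ours is the following. Lu, Sheng and Zuo \cite{LSZ} prove an Arakelov inequality under the hypothesis of Theorem A. Kim \cite{Kim:note} derives Beauville's inequality from the Kodaira-Spencer map, with a view to extending it to positive characteristic; Theorem B shows that a non-zero Kodaira-Spencer class does not suffice for such an extension. Estimates of the complex type are known under stronger hypotheses: see Kim \cite{Kim:height} for heights of points when the Kodaira-Spencer map has maximal rank, and Sun and Xu \cite{SunXu} for the invariants of $f$ when the surface is Hodge-Witt.

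The way we use instability goes back to Reider \cite{Reider} and, in characteristic $p$, to Shepherd-Barron \cite{SB}. Lemma \ref{lemma:points} is the classical estimate of Arakelov and Szpiro. Algebraic functions that satisfy Riccati equations are familiar in diophantine approximation since Mahler \cite{Mahler} and Osgood \cite{Osgood}. Kim, Thakur and Voloch \cite{KTV} relate them to the Kodaira-Spencer maps of superelliptic curves, in connection with heights of points.

The paper is organized as follows. Section \ref{section:conventions} fixes the notations and states the known results that we use. Section \ref{section:upper} contains the proof of Theorem A. In Section \ref{section:cyclic} we estimate the invariants of a family of cyclic covers of the line in terms of its branch points. In Section \ref{section:base} we construct the base curve and the functions $w_{i}$. Section \ref{section:TheoremB} puts the two together and proves Theorem B.

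\section{Conventions and notations}\label{section:conventions}
From now on $k$ is algebraically closed of characteristic $p>0$. A \textit{semistable fibration} of genus $g\geq 2$ is a morphism $f:X\rightarrow B$ from a smooth projective surface onto a smooth projective connected curve, with the following properties: the generic fiber is smooth of genus $g$; all fibers are connected, reduced and nodal; no fiber contains a $(-1)$-curve. We write $K=k(B)$ and $C/K$ for the generic fiber, $F$ for the numerical class of a fiber, and $\Sigma\subset B$ for the set of critical values. We use additive notation for invertible sheaves in intersection numbers. Notice that $\omega_{f}\cdot F=2g-2$, and that $\omega_{f}\cdot\Gamma\geq 0$ for every component $\Gamma$ of a fiber.

The logarithmic cotangent bundle $E=\Omega^{1}_{X}(\log f^{-1}(\Sigma))$ sits in an exact sequence
\begin{equation}\label{equation:extension}
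	0\rightarrow f^{\ast}\Omega^{1}_{B}(\log\Sigma)\rightarrow E\rightarrow\omega_{f}\rightarrow 0.
\end{equation}
Hence $c_{1}(E)\equiv\omega_{f}+\mu_{f}F$ and $c_{2}(E)=(2g-2)\mu_{f}$, so that
\begin{equation}\label{equation:discriminant}
	c_{1}(E)^{2}-4c_{2}(E)=\omega_{f}^{2}-4(g-1)\mu_{f}.
\end{equation}
Fix a non-zero $k$-derivation $\pd$ of $K$. It trivializes $\Omega^{1}_{K/k}$, and the restriction of (\ref{equation:extension}) to $C$ then defines the \textit{Kodaira-Spencer class} $\kappa_{f}\in H^{1}(C,T_{C})$. We let $\rho(f)$ be the rank of the cup product
\begin{displaymath}
	\kappa_{f}:H^{0}(C,\omega_{C})\longrightarrow H^{1}(C,\OO_{C}).
\end{displaymath}
Neither $\rho(f)$ nor the vanishing of $\kappa_{f}$ depends on $\pd$.

We need three standard relations:
\begin{align}
	&\omega_{f}^{2}\geq 0,\label{equation:positive}\\
	&12\lambda_{f}=\omega_{f}^{2}+\delta_{f},\label{equation:Noether}\\
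	&(8g+4)\lambda_{f}\geq g\,\delta_{f}.\label{equation:slope}
\end{align}
The first is in \cite{Szpiro}. The second is Noether's formula, that is, the degree of the Mumford isomorphism \cite{Mumford}. The third is the inequality of Cornalba-Harris and Xiao, proved in arbitrary characteristic by Moriwaki \cite{Moriwaki}.

The Hodge index theorem will be used in two forms. A $\QQ$-divisor $\Delta$ on $X$ with $\Delta\cdot F=0$ satisfies $\Delta^{2}\leq 0$. A divisor $\xi$ with $\xi^{2}>0$ and $\xi\cdot H>0$, for some ample $H$, satisfies $\xi\cdot F>0$.

Finally, let $\Fr$ be the absolute Frobenius of $X$. We use the following form of Bogomolov's theorem.
\begin{theorem}[\cite{Langer}, Th. 3.2; see also \cite{SB}]\label{theorem:Bogomolov}
Let $V$ be a vector bundle of rank $2$ on a smooth projective surface over $k$, and $H$ an ample divisor. If $c_{1}(V)^{2}>4c_{2}(V)$, then $\Fr^{e\ast}V$ fails to be slope semistable with respect to $H$ for some $e\geq 0$.
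\end{theorem}

\section{The upper bounds}\label{section:upper}
\subsection{The depth of the Kodaira-Spencer class}
Let $v$ be a derivation of the function field $K(C)$ that extends $\pd$. We say that $v$ is regular at a closed point $x\in C$ if it preserves $\OO_{C,x}$. As $C/K$ is smooth, there is always an extension $v_{0}$ of $\pd$ that is regular at $x$. The difference $v-v_{0}$ is a rational section of $T_{C}$, and its polar part at $x$ does not depend on $v_{0}$. We call it the polar part of $v$. Up to sign, $\kappa_{f}$ is the class in $H^{1}(C,T_{C})$ defined by the polar parts of $v$.

Consequently, for an effective divisor $Z$ on $C$, the following conditions are equivalent:
\begin{itemize}
	\item[--] the image of $\kappa_{f}$ in $H^{1}(C,T_{C}(Z))$ is zero;
	\item[--] $\pd$ has an extension to $K(C)$ whose poles are bounded by $Z$;
	\item[--] the inclusion $\omega_{C}(-Z)\subset\omega_{C}$ lifts to $E\mid_{C}$.
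\end{itemize}
\begin{definition}[Depth]
The \textit{depth} $d(f)$ is the least degree over $K$ of an effective divisor $Z$ that satisfies these conditions.
\end{definition}
Thus $d(f)\geq 1$ if and only if $\kappa_{f}\neq 0$.
\begin{lemma}\label{lemma:depth}
i. A non-zero morphism $M\rightarrow E\mid_{C}$ from an invertible sheaf of positive degree can exist only if $\deg M\leq 2g-2-d(f)$.

ii. We have $d(f)\geq\rho(f)$.

iii. If $p=2$, $g\geq 3$ and $\kappa_{f}\neq 0$, then $d(f)\geq 2$.
\end{lemma}
\begin{proof}
The bundle $E\mid_{C}$ is an extension of $\omega_{C}$ by $\OO_{C}$. If $\deg M>0$, the composite $M\rightarrow\omega_{C}$ is therefore non-zero, and identifies $M$ with a subsheaf $\omega_{C}(-Z)$ that lifts. This gives \textit{i}.

If $\kappa_{f}$ dies in $H^{1}(C,T_{C}(Z))$, then the cup product with $\kappa_{f}$ vanishes on $H^{0}(C,\omega_{C}(-Z))$. This subspace has codimension at most $\deg Z$, whence \textit{ii}.

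For \textit{iii}, suppose that $d(f)=1$. Take $\pd=d/dt$ for a separating element $t\in K$, so that $\pd^{2}=0$. There is an extension $v$ of $\pd$ whose only pole is a simple pole at a $K$-rational point $x$. Since $p=2$, the square $v^{2}$ is a derivation. It vanishes on $K$, so it is a vector field on $C$, and it is regular outside $x$. Let $z$ be a local parameter at $x$, and $v_{0}$ the extension of $\pd$ with $v_{0}(z)=0$, which is regular at $x$. Then $v=v_{0}+\eta\,\pd_{z}$, where $\eta$ has a simple pole, and
\begin{displaymath}
	v^{2}(z)=v_{0}(\eta)+\eta\,\pd_{z}\eta.
\end{displaymath}
The first term has a pole of order at most $1$ and the second a pole of order exactly $3$. Hence $v^{2}$ is a non-zero section of $T_{C}(3x)$. This is absurd, because the degree of this sheaf is $5-2g<0$.
\end{proof}

\subsection{Statement of the theorem}
\begin{theorem}\label{theorem:depth}
Let $f$ be a semistable fibration of genus $g\geq 2$, and $r$ a real number with
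\begin{displaymath}
	1\leq r\leq d(f),\qquad r\leq\max\left(1,\frac{g-1}{2}\right).
\end{displaymath}
Then $\mu_{f}\geq 0$ and
\begin{displaymath}
	\omega_{f}^{2}\leq\frac{4g(g-1)}{r+1}\,\mu_{f}.
\end{displaymath}
\end{theorem}
The proof occupies the next two subsections.

\subsection{Consequences of the Hodge index theorem}
\begin{lemma}\label{lemma:points}
Every effective $\QQ$-divisor $D$ on $X$ satisfies
\begin{displaymath}
	\omega_{f}\cdot D\geq\frac{D\cdot F}{4g(g-1)}\,\omega_{f}^{2}.
\end{displaymath}
\end{lemma}
\begin{proof}
We may assume that $D$ is an irreducible curve. If it lies in a fiber, the assertion is $\omega_{f}\cdot D\geq 0$. Otherwise its normalization $B'$ is finite over $B$ of degree $d=D\cdot F$, possibly inseparable. The surface $X\times_{B}B'$ has only singularities of type $A_{n}$. Its minimal resolution is a semistable fibration $f'$ over $B'$, and $\omega_{f'}$ is the pull-back of $\omega_{f}$. The curve $D$ defines a section $\sigma$ of $f'$, and
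\begin{displaymath}
	\omega_{f'}^{2}=d\,\omega_{f}^{2},\qquad \omega_{f'}\cdot\sigma=\omega_{f}\cdot D,\qquad \sigma^{2}=-\omega_{f'}\cdot\sigma.
\end{displaymath}
The class $(2g-2)\sigma-\omega_{f'}$ has degree $0$ on the fibers, so its square is non-positive. Expanding, we get $\omega_{f'}^{2}\leq 4g(g-1)\,\omega_{f'}\cdot\sigma$.
\end{proof}
\begin{lemma}\label{lemma:quadratic}
Let $D$ be an effective $\QQ$-divisor on $X$ with $d=D\cdot F\leq g-1$. Then
\begin{displaymath}
	\omega_{f}\cdot D-D^{2}\geq\frac{d(d+1)}{4g(g-1)}\,\omega_{f}^{2}.
\end{displaymath}
\end{lemma}
\begin{proof}
The class $(2g-2)D-d\,\omega_{f}$ has degree $0$ on the fibers. Therefore
\begin{displaymath}
	D^{2}\leq\frac{d}{g-1}\,\omega_{f}\cdot D-\frac{d^{2}}{4(g-1)^{2}}\,\omega_{f}^{2}.
\end{displaymath}
As $1-d/(g-1)\geq 0$, Lemma \ref{lemma:points} now yields
\begin{displaymath}
	\begin{split}
	\omega_{f}\cdot D-D^{2}&\geq\left(1-\frac{d}{g-1}\right)\frac{d\,\omega_{f}^{2}}{4g(g-1)}+\frac{d^{2}\,\omega_{f}^{2}}{4(g-1)^{2}}\\
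	&=\frac{d(d+1)}{4g(g-1)}\,\omega_{f}^{2}.\qedhere
	\end{split}
\end{displaymath}
\end{proof}
\begin{proposition}\label{proposition:subsheaf}
Let $e\geq 0$ and let $M\subset\Fr^{e\ast}E$ be a saturated invertible subsheaf. Write $M\cdot F=p^{e}(2g-2-d)$, and assume that $0<d\leq g-1$. Then
\begin{displaymath}
	\omega_{f}^{2}\leq\frac{4g(g-1)}{d+1}\,\mu_{f}.
\end{displaymath}
\end{proposition}
\begin{proof}
Since $M\cdot F>0$, the morphism $M\rightarrow\omega_{f}^{\otimes p^{e}}$ deduced from (\ref{equation:extension}) is not zero. Hence $M\equiv p^{e}(\omega_{f}-D)$ for an effective $\QQ$-divisor $D$ with $D\cdot F=d$. The quotient of $\Fr^{e\ast}E$ by $M$ is torsion free of rank one, so that
\begin{equation}\label{equation:c2}
	p^{2e}c_{2}(E)\geq M\cdot(p^{e}c_{1}(E)-M).
\end{equation}
After division by $p^{2e}$ this reads $(2g-2)\mu_{f}\geq(\omega_{f}-D)\cdot(D+\mu_{f}F)$, that is,
\begin{displaymath}
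	\omega_{f}\cdot D-D^{2}\leq d\,\mu_{f}.
\end{displaymath}
We conclude by Lemma \ref{lemma:quadratic}, dividing by $d$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:depth} and consequences}
\begin{proof}[Proof of Theorem \ref{theorem:depth}]
It is enough to find a number $d\geq r$ such that $(d+1)\omega_{f}^{2}\leq 4g(g-1)\mu_{f}$. Indeed, (\ref{equation:positive}) then gives both assertions. If $c_{1}(E)^{2}\leq 4c_{2}(E)$, then $d=g-1$ works, by (\ref{equation:discriminant}) and because $r\leq g-1$.

Assume from now on that $c_{1}(E)^{2}>4c_{2}(E)$, and fix an ample divisor $H$. By Theorem \ref{theorem:Bogomolov} there is a least $e\geq 0$ for which $\Fr^{e\ast}E$ is not semistable. Choose a saturated invertible subsheaf $M\subset\Fr^{e\ast}E$ such that $\xi=2M-p^{e}c_{1}(E)$ satisfies $\xi\cdot H>0$. The inequality (\ref{equation:c2}) holds for every saturated invertible subsheaf, and gives
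\begin{displaymath}
	\xi^{2}\geq p^{2e}\left(c_{1}(E)^{2}-4c_{2}(E)\right)>0.
\end{displaymath}
It follows that $\xi\cdot F>0$. Writing $M\cdot F=p^{e}(2g-2-d)$, we have
\begin{displaymath}
	\xi\cdot F=p^{e}(2g-2-2d),\qquad d<g-1.
\end{displaymath}
\textit{Case 1: $e=0$.} Lemma \ref{lemma:depth} \textit{i} shows that $d\geq d(f)\geq r$, and Proposition \ref{proposition:subsheaf} applies.\\
\textit{Case 2: $e>0$.} The bundle $\Fr^{e\ast}E=\Fr^{\ast}(\Fr^{(e-1)\ast}E)$ carries its canonical connection. This connection does not preserve $M$. Otherwise Cartier descent \cite[Th. 5.1]{Katz} would make $M$ the pull-back of a destabilizing subsheaf of $\Fr^{(e-1)\ast}E$, against the choice of $e$. So the connection induces a non-zero $\OO_{X}$-linear map
\begin{displaymath}
	M\longrightarrow(\Fr^{e\ast}E/M)\otimes\Omega^{1}_{X}.
\end{displaymath}
On the generic fiber this is a non-zero map
\begin{equation}\label{equation:xi}
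	\OO_{X}(\xi)\mid_{C}\longrightarrow\Omega^{1}_{X}\mid_{C}=E\mid_{C}.
\end{equation}
By Lemma \ref{lemma:depth} \textit{i} we get $p^{e}(2g-2-2d)\leq 2g-2$, hence $d\geq(g-1)/2$. If $g\geq 3$, then $d\geq r$ and Proposition \ref{proposition:subsheaf} applies to $M$.

If $g=2$, then $r=1$. Let $M_{1}\subset E$ be the saturated invertible subsheaf that generically agrees with the image of (\ref{equation:xi}). We have $M_{1}\cdot F\geq\xi\cdot F\geq 1$, while $M_{1}\cdot F\leq 2-d(f)\leq 1$ by Lemma \ref{lemma:depth} \textit{i}. So Proposition \ref{proposition:subsheaf} applies to $M_{1}$, with $e=0$ and $d=1$.
\end{proof}
\begin{corollary}\label{corollary:rank}
Let $f$ be a semistable fibration of genus $g\geq 2$ with $\kappa_{f}\neq 0$. The inequalities
\begin{displaymath}
	\omega_{f}^{2}\leq\frac{4g(g-1)}{r+1}\,\mu_{f},\qquad\lambda_{f}\leq\frac{g^{2}}{r+1}\,\mu_{f},\qquad\delta_{f}\leq\frac{4g(2g+1)}{r+1}\,\mu_{f}
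\end{displaymath}
hold in each of the following cases:

i. $r=1$;

ii. $1\leq r\leq\min(\rho(f),(g-1)/2)$;

iii. $r=2$, $p=2$ and $g\geq 5$.
\end{corollary}
\begin{proof}
In each case Lemma \ref{lemma:depth} allows us to apply Theorem \ref{theorem:depth}, which is the first inequality. From (\ref{equation:Noether}) and (\ref{equation:slope}) we get $4(g-1)\lambda_{f}\leq g\,\omega_{f}^{2}$, and so the second. The third follows from the second and (\ref{equation:slope}).
\end{proof}
\begin{proof}[Proof of Theorem A]
This is case \textit{i} of Corollary \ref{corollary:rank}.
\end{proof}

\section{Families of cyclic covers of the line}\label{section:cyclic}
\subsection{Statement of the proposition}
For the rest of the paper we fix integers $m>a\geq 2$ such that $a$ is prime to $pm$, and we put
\begin{equation}\label{equation:gamma}
	g=\frac{(a-1)(m-1)}{2},\qquad \gamma(a,m)=\frac{1}{a}\left(4g(g-1)-(a-2)^{2}\binom{m}{2}\right).
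\end{equation}
We assume $g\geq 2$. Theorem B only needs $a=2$, in which case $m=2g+1$ and $\gamma(2,m)=2g(g-1)$.

Let $B$ be a smooth projective connected curve over $k$, with function field $K$. Let $P$ be a divisor of degree $h$ on $B$, and let $w_{1},\ldots,w_{m}$ be distinct elements of $H^{0}(B,\OO(P))\subset K$. For $i\neq j$, the divisor
\begin{displaymath}
	P_{ij}=\gdiv(w_{i}-w_{j})+P
\end{displaymath}
is effective of degree $h$. We consider the smooth projective curve $C/K$ with affine equation
\begin{equation}\label{equation:curve}
	y^{a}=\Phi(w),\qquad\Phi(w)=\prod_{i=1}^{m}(w-w_{i}).
\end{equation}
It has genus $g$, and it is totally ramified over the $w_{i}$ and over $w=\infty$.
\begin{proposition}\label{proposition:cyclic}
Assume that the coefficients of $P$ and of all the $P_{ij}$ are divisible by $a$. Let $T\subset B$ be a finite set and $\tau\geq 0$ a number such that:
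\begin{itemize}
	\item[--] for distinct $i,j,l$, the divisors $P_{ij}$ and $P_{il}$ are disjoint outside $T$;
	\item[--] the part of each $P_{ij}$ supported on $T$ has degree at most $\tau$.
\end{itemize}
Then $C$ is the generic fiber of a semistable fibration $f:X\rightarrow B$, which is smooth outside the supports of the $P_{ij}$, and
\begin{equation}\label{equation:omega_lower}
	\omega_{f}^{2}\geq\gamma(a,m)\,h-a\,m(m-1)\,\tau.
\end{equation}
If $a=2$, then moreover
\begin{equation}\label{equation:delta_lower}
	\delta_{f}\geq m(m-1)(h-\tau).
\end{equation}
\end{proposition}
The model will be an admissible cover in the sense of Harris and Mumford \cite{HM}. We construct it directly, since the estimate is read off from the construction.

\subsection{Proof of Proposition \ref{proposition:cyclic}}
Put $\epsilon=1-1/a$.

\medskip\noindent\textit{Step 1. The ruled surface.} Let $Y_{0}\rightarrow B$ be the $\PP^{1}$-bundle obtained by adding a section at infinity $\sigma_{\infty}$ to the total space of $\OO(P)$. The $w_{i}$ define sections $\sigma_{i}$ disjoint from $\sigma_{\infty}$, and $\sigma_{i}$ meets $\sigma_{j}$ along $P_{ij}$. Numerically,
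\begin{displaymath}
	\sigma_{\infty}^{2}=-h,\qquad\sigma_{i}\equiv\sigma_{\infty}+hF,\qquad\omega_{Y_{0}/B}\equiv-2\sigma_{\infty}-hF.
\end{displaymath}
For a model $Y\rightarrow B$ of the $w$-line we set
\begin{displaymath}
	L_{Y}=\omega_{Y/B}+\epsilon(\sigma_{1}+\ldots+\sigma_{m}+\sigma_{\infty}),
\end{displaymath}
where the sections are understood as strict transforms. Then
\begin{displaymath}
	L_{Y_{0}}\equiv(\epsilon(m+1)-2)\,\sigma_{\infty}+(\epsilon m-1)hF.
\end{displaymath}
Since $\epsilon(m+1)-2=(2g-2)/a$ and $\epsilon(m-1)=2g/a$, we find
\begin{equation}\label{equation:L0}
	L_{Y_{0}}^{2}=(\epsilon(m+1)-2)\,\epsilon(m-1)\,h=\frac{4g(g-1)}{a^{2}}\,h.
\end{equation}

\noindent\textit{Step 2. Separating the sections.} Suppose that exactly $j\geq 2$ of the sections pass through a point. Their intersection multiplicities there are positive multiples of $a$, so we can blow up their common point $a$ times in succession. Each blow-up lowers $\binom{j}{2}$ intersection numbers by one, and lowers $L^{2}$ by $(\epsilon j-1)^{2}$. The first $a-1$ exceptional curves form a chain of $(-2)$-curves disjoint from the sections. We contract this chain, which does not change $L^{2}$. The remaining intersection multiplicities are still multiples of $a$, so we can repeat the operation. We end with a surface $Y\rightarrow B$ with nodal fibers, on which the $m+1$ sections are disjoint and avoid the nodes.

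Outside $T$ we always have $j=2$, and there are at most $\binom{m}{2}h$ blow-ups. Over $T$ we use $(\epsilon j-1)^{2}\leq 2\binom{j}{2}$, so the total loss there is at most $m(m-1)\tau$. As $2\epsilon-1=(a-2)/a$, formula (\ref{equation:L0}) gives
\begin{equation}\label{equation:LY}
	a\,L_{Y}^{2}\geq\gamma(a,m)\,h-a\,m(m-1)\,\tau.
\end{equation}

\noindent\textit{Step 3. The cover.} Let $\varphi:X'\rightarrow Y$ be the normalization of $Y$ in $K(C)$. We describe it near a fiber, with $\varpi$ a uniformizer on $B$. Multiplying $w$ by a power of $\varpi^{a}$, we may assume that $P$ does not meet this fiber. Every component of the fiber of $Y$ then has a coordinate
\begin{displaymath}
	x=(w-w_{i})/\varpi^{\nu a},\qquad\nu\geq 0,
\end{displaymath}
and every node has an equation $xx'=\varpi^{a}$, with $x$ of this form. All the differences $w_{i}-w_{j}$ have order divisible by $a$. Looking at the factors of $\Phi$ one by one, we see that locally on $Y$, up to a unit and an integral power of $\varpi^{a}$, the function $\Phi$ equals:
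\begin{itemize}
	\item[--] $1$, away from the sections and the nodes;
	\item[--] a local equation of $\sigma_{i}$, along $\sigma_{i}$;
	\item[--] the $(-m)$-th power of a local equation of $\sigma_{\infty}$, along $\sigma_{\infty}$;
	\item[--] $x^{j}$ for some $j$, at a node.
\end{itemize}
Recall that $a$ is prime to $pm$, so that units are $a$-th powers locally for the \'etale topology. In the first three cases $X'$ is therefore smooth over $B$, and $\varphi$ is \'etale except for tame ramification of index $a$ along the sections. In the last case put $a'=a/\gcd(a,j)$. Then $X'$ is \'etale locally a disjoint union of copies of
\begin{displaymath}
	\zeta\zeta'=\varpi^{a/a'},\qquad\text{with}\quad x=\zeta^{a'},\quad x'=\zeta'^{\,a'},
\end{displaymath}
and $dx/x=a'\,d\zeta/\zeta$. We conclude that $X'\rightarrow B$ has reduced nodal fibers, that it is smooth outside the supports of the $P_{ij}$, and that $\omega_{X'/B}\equiv\varphi^{\ast}L_{Y}$. In particular $\omega_{X'/B}^{2}=a\,L_{Y}^{2}$.

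We obtain $X$ by resolving the $A_{n}$ singularities of $X'$ and contracting the $(-1)$-curves in the fibers. Both operations keep the fibers reduced and nodal. The first preserves $\omega^{2}$, and the second can only increase it. Hence (\ref{equation:omega_lower}) follows from (\ref{equation:LY}).

\medskip\noindent\textit{Step 4. The nodes for $a=2$.} Over a point outside $T$, the sections $\sigma_{i}$ of $Y_{0}$ meet only in pairs. The normalization of $Y_{0}$ in $K(C)$ then has an irreducible nodal fiber, hence a stable one. A point where $\sigma_{i}$ and $\sigma_{j}$ meet with multiplicity $n$ gives a singularity $y^{2}=(w-w_{i})(w-w_{j})$, up to a unit, which is of the form $\zeta\zeta'=\varpi^{2n}$. It contributes $2n$ to $\delta_{f}$. Each of the $\binom{m}{2}$ divisors $P_{ij}$ has degree at least $h-\tau$ outside $T$, and (\ref{equation:delta_lower}) follows. \qed

\section{A wildly ramified base curve}\label{section:base}
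\subsection{The construction}
We keep the integers $a$ and $m$ of Section \ref{section:cyclic}, and let $q>1$ be a power of $p$.
\begin{construction}\label{construction:base}
\hspace{0cm}\\
\textit{Step 1.} Choose polynomials $\ell_{1},\ldots,\ell_{m}\in k[t]$ of degree one such that:
\begin{itemize}
	\item[--] their leading coefficients are distinct;
	\item[--] their constant terms are distinct;
	\item[--] no three of them take the same value at a point of $k$.
\end{itemize}
For instance, take $\ell_{i}=\alpha_{i}t+\alpha_{i}^{2}$, where the $\alpha_{i}\in k^{\times}$ have distinct squares. Define
\begin{displaymath}
	c_{i}=t\,\ell_{i}^{q^{2}},\qquad\text{so that}\quad c_{i}-c_{j}=t\,(\ell_{i}-\ell_{j})^{q^{2}}.
\end{displaymath}
Let $S\subset\PP^{1}(k)$ consist of $0$, $\infty$ and the zeros of the $\ell_{i}$ and of the $\ell_{i}-\ell_{j}$, $i\neq j$. Then $\# S-2\leq\binom{m+1}{2}$.\\
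\textit{Step 2.} Let $K_{0}$ be obtained from $k(t)$ by adjoining an $a(q-1)$-th root of $t-\beta$ for every $\beta\in S\setminus\lbrace\infty\rbrace$. The corresponding cover $\pi_{0}:B_{0}\rightarrow\PP^{1}$ is tame. It is unramified outside $S$, and has ramification index $a(q-1)$ at every point over $S$. Choose $\theta_{i}\in K_{0}$ with $\theta_{i}^{q-1}=c_{i}$.\\
\textit{Step 3.} In a separable closure of $K_{0}$, choose $z_{i}$ with $z_{i}^{q}-z_{i}=\theta_{i}$. Put $K=K_{0}(z_{1},\ldots,z_{m})$, let $\pi:B\rightarrow\PP^{1}$ be the corresponding cover, and write $n=\deg\pi$. Finally define
\begin{displaymath}
	w_{i}=\theta_{i}/z_{i}=z_{i}^{q-1}-1.
\end{displaymath}
Then $w_{i}^{q-1}(w_{i}+1)=\theta_{i}^{q-1}$. In other words,
\begin{equation}\label{equation:trinomial}
	\phi(w_{i})=c_{i},\qquad\text{where}\quad\phi(w)=w^{q}+w^{q-1}.
\end{equation}
\end{construction}

\subsection{The genus of the base}
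The point of the next estimate is that its main term does not depend on the number $m$ of Artin-Schreier equations.
\begin{proposition}\label{proposition:genus}
The genus $b$ of $B$ satisfies
\begin{displaymath}
	2b-2+\#\pi^{-1}(S)\leq n\left(q+3+\binom{m+1}{2}\right).
\end{displaymath}
\end{proposition}
\begin{proof}
Let $b_{0}$ be the genus of $B_{0}$, $n_{0}=\deg\pi_{0}$ and $S_{0}=\pi_{0}^{-1}(S)$. By tameness,
\begin{equation}\label{equation:tame}
	2b_{0}-2+\# S_{0}=n_{0}(\# S-2).
\end{equation}
All the $c_{i}$ have degree $q^{2}+1$. So the $\theta_{i}$ have a common polar divisor $\Theta$, which lies over $\infty$ and has degree $n_{0}(q^{2}+1)/(q-1)\leq n_{0}(q+3)$.

The cover $B\rightarrow B_{0}$ is Galois and unramified outside $\Theta$. Its group $G$ embeds in $\FF_{q}^{m}$ by $\sigma\mapsto(\sigma z_{i}-z_{i})_{i}$. Every character $\chi:G\rightarrow\FF_{p}$ is thus the restriction of $(x_{i})_{i}\mapsto\mathrm{Tr}_{\FF_{q}/\FF_{p}}(\sum\nu_{i}x_{i})$, for some $\nu_{i}\in\FF_{q}$. It is the character of the Artin-Schreier equation
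\begin{displaymath}
	\zeta^{p}-\zeta=\sum_{i}\nu_{i}\theta_{i},
\end{displaymath}
as one sees by taking for $\zeta$ the sum of the $(\sum\nu_{i}z_{i})^{p^{j}}$ over $1\leq p^{j}<q$. The Swan conductor $\sw_{x}(\chi)$ at a point $x\in B_{0}$ is at most the order of the pole of the right hand side. Hence $\sw_{x}(\chi)\leq\ord_{x}\Theta$.

By the conductor-discriminant formula \cite[Ch. VI]{Serre}, the degree of the different above $x$ is the sum of $1+\sw_{x}(\chi)$ over the characters that are ramified at $x$. On the other hand, the number of points of $B$ above $x$ is the number of characters that are unramified at $x$. The Riemann-Hurwitz formula therefore reads
\begin{displaymath}
	\begin{split}
	2b-2+\#\pi^{-1}(S)&=\# G\,(2b_{0}-2)+\sum_{x\in S_{0}}\sum_{\chi}(1+\sw_{x}(\chi))\\
	&\leq\# G\,(2b_{0}-2+\# S_{0}+\deg\Theta).
	\end{split}
\end{displaymath}
It remains to insert (\ref{equation:tame}) and $n=n_{0}\cdot\# G$.
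\end{proof}

\subsection{The functions $w_{i}$}
\begin{proposition}\label{proposition:roots}
i. The $w_{i}$ are distinct and have a common polar divisor $P$, of degree $h=n(q^{2}+1)/q$.

ii. The divisors $P_{ij}=\gdiv(w_{i}-w_{j})+P$ are supported in $\pi^{-1}(S\setminus\lbrace\infty\rbrace)$.

iii. The hypotheses of Proposition \ref{proposition:cyclic} hold with $T=\pi^{-1}(0)$ and $\tau=n$.

iv. The derivation $\pd=t\,d/dt$ of $K$ satisfies $\pd w_{i}=-w_{i}(w_{i}+1)$ for all $i$.
\end{proposition}
\begin{proof}
The $w_{i}$ are distinct because the $c_{i}$ are. By (\ref{equation:trinomial}) they are integral over $k[t]$. At a point of $B$ over $\infty$, the same equation gives $q\ord(w_{i})=\ord(c_{i})=(q^{2}+1)\ord(t)$. This proves \textit{i}.

At such a point we also have
\begin{displaymath}
	(w_{i}-w_{j})^{q}=(c_{i}-c_{j})-w_{i}^{q-1}+w_{j}^{q-1}.
\end{displaymath}
The polynomial $c_{i}-c_{j}$ has degree $q^{2}+1$, since the leading coefficients of the $\ell_{i}$ are distinct. So it dominates the right hand side, and $\ord(w_{i}-w_{j})=\ord(w_{i})$. Thus $P_{ij}$ has no point over $\infty$. At any other point of $B$, the function $w_{i}-w_{j}$ divides $\phi(w_{i})-\phi(w_{j})$ in the local ring, so that
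\begin{equation}\label{equation:divides}
	0\leq\ord(w_{i}-w_{j})\leq\ord\left(t\,(\ell_{i}-\ell_{j})^{q^{2}}\right).
\end{equation}
This gives \textit{ii}.

Since $\ell_{i}(0)\neq\ell_{j}(0)$, the inequality (\ref{equation:divides}) shows that the part of $P_{ij}$ over $0$ has degree at most $n$. It also shows that a common point of $P_{ij}$ and $P_{il}$ outside $T$ would lie over a point where $\ell_{i}=\ell_{j}=\ell_{l}$, and there is no such point. To check the divisibility by $a$, observe that the $w_{i}$ belong to the subfield
\begin{displaymath}
	K_{1}=k(t,\theta_{1},\ldots,\theta_{m},z_{1},\ldots,z_{m}).
\end{displaymath}
The prime-to-$p$ parts of the ramification indices of $K_{1}/k(t)$ divide $q-1$. For $K/k(t)$ they are equal to $a(q-1)$ at all points over $S$. Hence the ramification indices of $K/K_{1}$ at these points are divisible by $a$. The divisors $P$ and $P_{ij}$ are pulled back from $K_{1}$ and supported over $S$, which proves \textit{iii}.

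Finally, $K/k(t)$ is separable, so $\pd$ extends to $K$. We have $\pd c_{i}=c_{i}$ and $\phi'(w)=-w^{q-2}$. Differentiating (\ref{equation:trinomial}) we obtain $-w_{i}^{q-2}\,\pd w_{i}=w_{i}^{q-1}(w_{i}+1)$, which is \textit{iv}.
\end{proof}

\section{Optimality of the constants}\label{section:TheoremB}
Let $B$ and $w_{1},\ldots,w_{m}$ be given by Construction \ref{construction:base}. By Propositions \ref{proposition:cyclic} and \ref{proposition:roots}, the curve (\ref{equation:curve}) is the generic fiber of a semistable fibration of genus $g$ over $B$. We denote it by $f_{q}$.
\begin{proposition}\label{proposition:KS}
We have $\rho(f_{q})=a-1$. In particular, the Kodaira-Spencer class of $f_{q}$ is not zero.
\end{proposition}
\begin{proof}
Extend $\pd=t\,d/dt$ to a derivation $v$ of $K(w)$ by $v(w)=-w(w+1)$, and then to $K(C)$. By Proposition \ref{proposition:roots} \textit{iv},
\begin{displaymath}
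	v(w-w_{i})=-(w-w_{i})(w+w_{i}+1),
\end{displaymath}
and consequently
\begin{displaymath}
	v(y)=-\frac{y}{a}\sum_{i=1}^{m}(w+w_{i}+1).
\end{displaymath}
So $v$ preserves the ring $K[w,y]$ of the smooth affine curve (\ref{equation:curve}). Its only possible pole is the $K$-rational point $\infty$ of $C$ above $w=\infty$.

Let $z$ be a local parameter at $\infty$. Write $v=v_{0}+\eta\,\pd_{z}$, where $v_{0}$ is the extension of $\pd$ with $v_{0}(z)=0$. The function $u=1/w$ is $z^{a}$ times a unit, and $v(u)=1+u$. Hence
\begin{displaymath}
	\eta\,\pd_{z}u=1+u-v_{0}(u)
\end{displaymath}
is a unit. As $p\nmid a$, the function $\pd_{z}u$ has order $a-1$, and so $\eta$ has a pole of order exactly $a-1$.

By Serre duality, $\rho(f_{q})$ is the rank of the bilinear form
\begin{displaymath}
	(\alpha,\beta)\longmapsto\Res_{\infty}\left(\eta\,\pd_{z}\otimes\alpha\otimes\beta\right)
\end{displaymath}
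on $H^{0}(C,\omega_{C})$. This form is pulled back from a non-degenerate form on the space $\omega_{C}/\omega_{C}(-(a-1)\infty)$, of dimension $a-1$. The orders of the poles at $\infty$ of the elements of $K[w,y]$ form the semigroup generated by $a$ and $m>a$. Thus $h^{0}(C,\OO_{C}((a-1)\infty))=1$. By Riemann-Roch, $H^{0}(C,\omega_{C})$ surjects onto $\omega_{C}/\omega_{C}(-(a-1)\infty)$, and the rank is $a-1$.
\end{proof}
\begin{theorem}\label{theorem:lower}
For fixed $a$ and $m$ we have $\mu_{f_{q}}>0$ for large $q$, and
\begin{displaymath}
	\liminf_{q\to\infty}\frac{\omega_{f_{q}}^{2}}{\mu_{f_{q}}}\geq\gamma(a,m).
\end{displaymath}
If $a=2$, then also $\displaystyle\liminf_{q\to\infty}\delta_{f_{q}}/\mu_{f_{q}}\geq 2g(2g+1)$.
\end{theorem}
\begin{proof}
The singular fibers of $f_{q}$ lie over $S$. Proposition \ref{proposition:genus} therefore gives
\begin{displaymath}
	\mu_{f_{q}}\leq n\left(q+3+\binom{m+1}{2}\right).
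\end{displaymath}
The number $\gamma(a,m)$ is positive. Indeed $4g(g-1)\geq 2g^{2}=(a-1)^{2}(m-1)^{2}/2$, and $(a-1)^{2}(m-1)>(a-2)^{2}m$ because $m>a$. Since $h\geq nq$ and $\tau=n$, Proposition \ref{proposition:cyclic} gives
\begin{displaymath}
	\omega_{f_{q}}^{2}\geq n\left(\gamma(a,m)\,q-a\,m(m-1)\right)
\end{displaymath}
and, when $a=2$,
\begin{displaymath}
	\delta_{f_{q}}\geq n\cdot 2g(2g+1)(q-1).
\end{displaymath}
For large $q$ we thus have $\omega_{f_{q}}^{2}>0$, and then $\mu_{f_{q}}>0$ by Theorem A and Proposition \ref{proposition:KS}. The degree $n$ cancels in the quotients, and the theorem follows.
\end{proof}
\begin{proof}[Proof of Theorem B]
Since $p$ is odd, we may take $a=2$ and $m=2g+1$. The generic fiber of $f_{q}$ is hyperelliptic, and its Kodaira-Spencer class is not zero by Proposition \ref{proposition:KS}. Theorem \ref{theorem:lower} and Theorem A together show that
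\begin{displaymath}
	\omega_{f_{q}}^{2}/\mu_{f_{q}}\to 2g(g-1),\qquad\delta_{f_{q}}/\mu_{f_{q}}\to 2g(2g+1).
\end{displaymath}
The sum of these limits is $6g^{2}$. By (\ref{equation:Noether}), $\lambda_{f_{q}}/\mu_{f_{q}}$ tends to $g^{2}/2$.
\end{proof}
\begin{corollary}\label{corollary:two}
Let $p=2$, and let $g\geq 6$ with $g\not\equiv 2\bmod 3$. The least constant $c$ such that $\omega_{f}^{2}\leq c\,\mu_{f}$ for all semistable fibrations of genus $g$ over $k$ with $\kappa_{f}\neq 0$ satisfies
\begin{displaymath}
	\frac{g(7g-9)}{6}\leq c\leq\frac{4g(g-1)}{3}.
\end{displaymath}
\end{corollary}
\begin{proof}
The upper bound is Corollary \ref{corollary:rank} \textit{iii}. For the lower bound, apply Proposition \ref{proposition:KS} and Theorem \ref{theorem:lower} with $a=3$ and $m=g+1$.
\end{proof}
\begin{remark}
The dependence on the rank in Corollary \ref{corollary:rank} \textit{ii} is correct up to a factor $2$ in large genus, when $p\nmid r+1$. Indeed, for $a=r+1$ the fibrations $f_{q}$ have $\rho(f_{q})=r$, and
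\begin{displaymath}
	\gamma(a,m)\cdot\frac{r+1}{4g(g-1)}\to 1-\frac{(r-1)^{2}}{2r^{2}}>\frac{1}{2}\qquad\text{as}\quad m\to\infty.
\end{displaymath}
\end{remark}
\begin{remark}\label{remark:ordinary}
In Theorem B, one can require that a given smooth hyperelliptic curve $y^{2}=\prod_{i=1}^{2g+1}(w-e_{i})$ over $k$ be a fiber of every $f_{q}$. For a general $c\in k$ the values $\phi(e_{i}+c)$ are distinct and non-zero, because the coefficient of $c^{q-2}$ in $\phi(e_{i}+c)-\phi(e_{j}+c)$ is $e_{j}-e_{i}$. After a translation we may assume this for $c=0$. Choose $\ell_{i}$ with $\ell_{i}(1)^{q^{2}}=\phi(e_{i})$ and with general leading coefficients. The conditions of Construction \ref{construction:base} hold, and $1\notin S$. As $z_{i}$ runs through its $q$ possible values, $w_{i}$ runs through all the roots of (\ref{equation:trinomial}). So we can arrange that $w_{i}=e_{i}$, for all $i$, at some point of $B$ over $t=1$. Our estimates do not depend on these choices.

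Ordinary hyperelliptic curves exist in every genus and every odd characteristic \cite{GlassPries}, and ordinarity is an open condition. Hence the constants of Theorem A remain optimal among generically ordinary fibrations.
\end{remark}

\end{document}
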